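\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\wt}{\widetilde}
\newcommand{\inte}{\operatorname{int}}

\title{\bf A necessary and sufficient condition for full homotopical complexity of orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a homeomorphism isotopic to the identity of a closed orientable surface of genus at least two. Addas-Zanata and Jacoia showed that a fully essential system of curves forces periodic orbits in every homotopy class. For $C^{1+\epsilon}$ diffeomorphisms, it also forces a saddle in the universal cover whose unstable manifold crosses topologically every translate of its stable manifold. We prove that each of these conclusions holds if and only if zero is interior to the ergodic homological rotation set. In that case every class is realized at all times above a constant multiple of its length, and the saddle can be chosen with $C^1$-transverse intersections for all deck transformations. The statement about saddles is false in class $C^1$: on every closed orientable surface, $C^1$ diffeomorphisms without hyperbolic periodic saddles are $C^0$-dense among orientation preserving diffeomorphisms. In particular, Katok's horseshoe theorem fails for $C^1$ surface diffeomorphisms.
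\end{abstract}

\section{Introduction}

\subsection{Preliminaries}

For a torus homeomorphism isotopic to the identity, one condition accounts for complicated dynamics in the plane: the origin is interior to the rotation set of a lift. It implies that every integer translation is realized by a periodic orbit \cite{Fr}. For $C^{1+\epsilon}$ diffeomorphisms, it gives a saddle whose unstable manifold crosses all integer translates of its stable manifold \cite{A}. This paper is about the corresponding statements in higher genus.

Let $S$ be a closed oriented hyperbolic surface, $\pi:\D\to S$ its universal cover and $\Gamma=Deck(\pi)$. We write $\|g\|$ for the translation length of $g\in\Gamma$, and $|g|$ for its word length in a fixed finite generating set. A homeomorphism $f$ isotopic to the identity has a \emph{natural lift} $\wt f$. It commutes with $\Gamma$, moves points a bounded distance and extends by the identity to $\partial\D$.

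We say that $g$ is \emph{realized at time $n\ge1$} if $\wt f^n(\wt x)=g(\wt x)$ for some $\wt x\in\D$. This depends only on the conjugacy class of $g$. If $g\ne Id$, the periodic orbit of $\pi(\wt x)$ \emph{follows} the primitive oriented closed geodesic covered by the axis of $g$.

\begin{description}
\item[Definition (Systems of curves):] Let $\gamma_1,\dots,\gamma_k$ be distinct oriented closed geodesics, each followed by a periodic orbit of $f$. Suppose that they \emph{fill}, that is, the complement of their union consists of disks. The system is \emph{fully essential} if it contains each curve with both orientations. It is \emph{balanced} if $\sum t_i[\gamma_i]=0$ in $H_1(S,\R)$ for some $t_1,\dots,t_k>0$.
\end{description}

Two compact oriented arcs in $\D$, neither containing an endpoint of the other, have an algebraic intersection number $\alpha\cdot\sigma$. Two curves \emph{cross topologically} if they contain arcs with $\alpha\cdot\sigma\ne0$. The topologically transverse intersections of \cite{AJ} have this property, so theorems 1 and 2 of that paper give the following.

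\begin{theoremA}[Addas-Zanata and Jacoia]
If $f$ has a fully essential system of curves, then every $g\in\Gamma$ is realized at some time. If moreover $f$ is a $C^{1+\epsilon}$ diffeomorphism, then $\wt f$ has a hyperbolic periodic saddle $\wt p$ such that $W^u(\wt p)$ and $W^s(g(\wt p))$ cross topologically for every $g\in\Gamma$.
\end{theoremA}

Our definition of a fully essential system is that of the arXiv version of \cite{AJ}. The journal version, as we recall it, also admits oriented curves satisfying a connectedness condition in $\D$. Any such variant implies condition 4 of theorem \ref{t1} below, so the difference will not matter.

\subsection{Rotation vectors and rotation sets}

Follow a point $x$ for time $n$ along the isotopy, close the resulting path by an arc of bounded length, and divide the homology class of this loop by $n$. If $\mu$ is an ergodic invariant probability, the result converges for $\mu$-almost every $x$ to a vector $\rho(\mu)\in H_1(S,\R)$. The set of these vectors is the \emph{ergodic rotation set} $\rho_{erg}(f)$. A periodic orbit realizing $g$ at time $n$ has rotation vector $[g]/n$. The intersection form on $H_1(S,\R)$ is denoted $\wedge$.

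\subsection{Main motivation}

Theorem A leaves three questions. What is the exact hypothesis? Can the crossings be made transverse? Is the H\"older condition on the derivative needed?

Concerning the first, Boyland \cite{B2} related rotation sets of relative pseudo-Anosov maps to transitivity in the Abelian cover. Guih\'eneuf and Militon \cite{GM} proved that $\rho_{erg}(f)$ has nonempty interior exactly when $f$ is isotopic to a pseudo-Anosov map relative to a finite set. The shape of $\rho_{erg}(f)$ is described in \cite{GGL}. Convexity and bounded deviations, which are the homological results of \cite{AJ}, have been studied for homeomorphisms by Guih\'eneuf \cite{G1,G2}, and Garc\'ia-Sassi and Tal \cite{GT} built a mixing factor on the surface. We have not found in these works a criterion for the realization of all of $\Gamma$.

Concerning the second, for $C^\infty$ maps the dynamical Sard lemma of Buzzi, Crovisier and Sarig \cite{BCS} turns topological crossings between horseshoes into transverse ones. Crovisier, Garc\'ia-Sassi, Lima and Tal \cite{CGLT} use it to single out one essential homoclinic class. In finite regularity that lemma requires a lower bound on transverse dimensions, which is not available here.

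The third question leads to Katok's theorem \cite{K} that a $C^{1+\epsilon}$ surface diffeomorphism with positive entropy has a hyperbolic horseshoe. In class $C^1$ this is known under a dominated splitting \cite{Ge} or after a perturbation \cite{Gan,WL}. Other parts of Pesin theory fail in class $C^1$ \cite{BCSh}, but we know of no earlier counterexample to this theorem.

\subsection{Precise statements of the main results}

\begin{theorem}\label{t1}
For a homeomorphism $f:S\to S$ isotopic to the identity, the following are equivalent.
\begin{enumerate}
\item $0\in\inte\rho_{erg}(f)$.
\item $f$ has a balanced system of curves.
\item $f$ has a fully essential system of curves.
\item Every $g\in\Gamma$ is realized at some time.
\item There is $C>0$ such that every $g\in\Gamma$ is realized at every time $n\ge\max(1,C\|g\|)$.
\end{enumerate}
\end{theorem}

\begin{description}
\item[Remark:] Condition 5 is optimal up to the constant, since realization at time $n$ implies $\|g\|\le n\sup_{\wt x} d(\wt x,\wt f(\wt x))$. By condition 2, one periodic orbit following a filling null-homologous geodesic already forces all homotopy classes.
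\end{description}

\begin{theorem}\label{t2}
Let $f:S\to S$ be a $C^{1+\epsilon}$ diffeomorphism isotopic to the identity. Then $0\in\inte\rho_{erg}(f)$ if and only if $\wt f$ has a hyperbolic periodic saddle $\wt p$ such that, for every $g\in\Gamma$, the curves $W^u(\wt p)$ and $W^s(g(\wt p))$ have a $C^1$-transverse intersection at a point other than $\wt p$.
\end{theorem}

\begin{theorem}\label{t3}
Every orientation preserving diffeomorphism of a closed oriented surface is a $C^0$ limit of $C^1$ diffeomorphisms that have no hyperbolic periodic saddle.
\end{theorem}

\begin{corollary}\label{c1}
Among the $C^1$ diffeomorphisms of $S$ isotopic to the identity with $0\in\inte\rho_{erg}(f)$, those having a saddle as in theorem \ref{t2} form a $C^1$-open and dense subset.
\end{corollary}

\begin{corollary}\label{c2}
There is a $C^1$ diffeomorphism of $S$, isotopic to the identity, with a fully essential system of curves and positive topological entropy, but without hyperbolic periodic saddles. So the second part of theorem A, theorem \ref{t2} and Katok's horseshoe theorem are all false in class $C^1$.
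\end{corollary}

The examples we construct have sinks and sources. We do not decide the area-preserving $C^1$ case.

The proof of theorem \ref{t1} follows \cite{AJ} in passing to a relative pseudo-Anosov map and letting periodic orbits push invariant curves. The new point is that a gap in a certain limit set would give a geodesic crossed in only one direction. Theorem \ref{t2} starts from theorem A and applies Pesin theory to a measure whose returns to any set of positive measure generate $\Gamma$. For theorem \ref{t3}, we alternate between shrinking the angle of the hyperbolic splitting somewhere on each orbit and using the small angles to weaken periodic orbits.

\section{Some background, auxiliary results and their proofs}

\subsection{Results that we quote}

Besides the Nielsen--Thurston classification and Markov partitions for pseudo-Anosov maps \cite{FLP}, we use the following.

\begin{description}
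\item[Brouwer's theorem] \cite{Fr2}. An orientation preserving plane homeomorphism with a bounded forward orbit has a fixed point.

\item[Handel's global shadowing] \cite{H,B1}; see also \cite[subsection 2.7]{AJ}. Suppose that $f$ is isotopic to the identity, and isotopic relative to a finite invariant set $P$ to a map $\phi$ that is pseudo-Anosov relative to $P$. Then there are a compact invariant set $W$ and a continuous surjection $s:W\to S$ with $sf=\phi s$. It has an equivariant lift $\wt s$, at bounded distance from the inclusion, with $\wt s\wt f=\wt\phi\wt s$.

\item[Lellouch's theorem] \cite[Theorem C]{Le}, as stated in \cite[section 2]{GM}. If $v,v'\in\rho_{erg}(f)$ and $v\wedge v'\ne0$, then every point of the triangle with vertices $0,v,v'$ is a limit of rotation vectors of periodic orbits.

\item[Pesin theory.] Let $\Phi$ be a $C^{1+\epsilon}$ diffeomorphism of $S$ and $\mu$ an ergodic measure of positive entropy. By Ruelle's inequality, $\mu$ is hyperbolic.
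\begin{itemize}
\item[(P1)] Almost every point lies in arbitrarily small open disks bounded by arcs of stable and unstable manifolds of periodic saddles \cite{dCP}, \cite[Proposition 2.19]{BCS}.
\item[(P2)] For each $\eta>0$ there is a set $\Lambda$ of positive measure and diameter less than $\eta$ with the following properties. If $x,\Phi^n(x)\in\Lambda$ and $n\ge1$, there is a hyperbolic saddle $y=\Phi^n(y)$ with $d(\Phi^jx,\Phi^jy)<\eta$ for $0\le j\le n$. For any two saddles $y,y'$ so obtained, the local manifolds $W^u_\eta(y)$ and $W^s_\eta(y')$ meet transversely \cite[Main Lemma and section 4]{K}.
\end{itemize}
\end{description}

A natural lift always has a fixed point. Otherwise the geodesics from $\wt x$ to $\wt f(\wt x)$ would define a nonvanishing vector field on $S$.

\subsection{On balanced systems of curves}

In this subsection and the next, $\gamma_1,\dots,\gamma_k$ is a balanced system for $f$.

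\begin{lemma}\label{twoway}
Every complete geodesic of $\D$ is crossed in both directions by oriented lifts of the $\gamma_i$.
\end{lemma}

\begin{proof}
The lifts cut $\D$ into convex polygons of bounded diameter. So the number $N(T)$ of lifts crossing a segment of length $T$ of the given geodesic tends to infinity with $T$. This also holds if the geodesic is itself a lift. Project the segment to $S$ and close it by a geodesic arc of bounded length, obtaining a loop $c_T$. If all crossings had the same sign, we would get
\[
0=\Big|[c_T]\wedge\sum t_i[\gamma_i]\Big|\ge(\min t_i)\,N(T)-O(1),
\]
which is impossible for large $T$.
\end{proof}

For each $i$, choose an orbit $O_i$ of least period among those following $\gamma_i$, and put $P=\bigcup O_i$. The next argument goes back to Llibre and MacKay \cite{LM}. The minimality of the periods lets us avoid passing to a power of $f$.

\begin{lemma}\label{pA}
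The map $f$ is isotopic relative to $P$ to a map $\phi$ that is pseudo-Anosov relative to $P$.
\end{lemma}

\begin{proof}
Let $\phi$ be a Thurston canonical form of $f$ relative to $P$. The natural lifts $\wt\phi$ and $\wt f$ agree on $\pi^{-1}(P)$, where all orbits are unbounded. Hence $\phi$ does not have finite order.

Suppose that a reducing curve is essential in $S$. A power of $\wt\phi$ preserves each lift of this curve, and both of its sides, because $\wt\phi$ is the identity on $\partial\D$. By lemma \ref{twoway}, some orbit in $\pi^{-1}(P)$ goes from one side to the other, a contradiction.

Suppose that a reducing curve bounds a disk $\Delta$, which then contains at least two points of $P$. The iterates of $\Delta$ are equal or disjoint. Let $q$ be its period, and write $\wt\phi^q(\wt\Delta)=h(\wt\Delta)$ for a lift $\wt\Delta$. Then $h^{-1}\wt f^q$ permutes the finite set $\wt\Delta\cap\pi^{-1}(P)$. So $h\ne Id$, and all points of $P\cap\Delta$ follow the geodesic determined by $h$. They therefore lie in one orbit $O_i$, whose period is $q\cdot\#(P\cap\Delta)>q$. By Brouwer's theorem, $h^{-1}\wt f^q$ has a fixed point. This gives an orbit of period at most $q$ following $\gamma_i$, contrary to the choice of $O_i$.
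\end{proof}

\subsection{The relative pseudo-Anosov case}

Take a Markov partition for $\phi$ with small rectangles, and lift it to $\D$. For lifted rectangles, write $R\xrightarrow{n}R'$ if $\wt\phi^n(\inte R)$ meets $\inte R'$. By the Markov property, these arrows can be composed, and every bi-infinite chain of arrows is followed by an orbit in the closed rectangles. Since $\phi$ is mixing, there is $n_0$ such that, for all $R,R'$ and $n\ge n_0$, we have $R\xrightarrow{n}g(R')$ for some $g\in\Gamma$.

\begin{proposition}\label{graph}
There are a lifted rectangle $R_0$ and a constant $C_1$ such that $R_0\xrightarrow{n}g(R_0)$ for all $g\in\Gamma$ and all $n\ge C_1(1+|g|)$.
\end{proposition}

\begin{proof}
Consider the finitely many rectangles containing a given fixed point of $\wt\phi$. Each has an arrow of length one to one of them. Hence $R_0\xrightarrow{m}R_0$ for some $R_0$ and $m\ge1$. Put $\psi=\wt\phi^m$ and $U=\inte R_0$, and fix $o\in U$.

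The \emph{limit set} of $X\subset\D$ is $\overline X\cap\partial\D$, with the closure taken in $\overline\D$. Two points of $\partial\D$ are \emph{joined in $X$} if they are the limits at the two ends of a path $\R\to X$.

\medskip\noindent\emph{Claim. Suppose that $\psi(X)\subset X$, that the limit set $I$ of $X$ has at least two points, and that $I$ has a dense subset any two points of which are joined in $X$. Then $I=\partial\D$.}
\medskip

Otherwise, let $J$ be a component of $\partial\D\setminus I$, with endpoints $a\ne b$. Let $V$ be the component of $\overline\D\setminus\overline X$ containing $J$. The set $\psi^{-1}(V)$ is connected, avoids $\overline X$ and contains $J$. Thus $\psi^{-1}(V)\subset V$.

Apply lemma \ref{twoway} to the geodesic from $a$ to $b$. It gives a $\psi$-orbit in $\pi^{-1}(P)$ converging in the future to a point of $J$ and in the past to a point $\alpha\in\partial\D\setminus\overline J$. This orbit eventually lies in $V$, so it lies entirely in $V$. But $X$ contains a path joining points arbitrarily close to $a$ and $b$, and such a path separates $J$ from a neighborhood of $\alpha$. This contradiction proves the claim.

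\medskip
Now define
\[
\Sigma=\{g\in\Gamma:\psi^n(U)\cap g(U)\ne\emptyset\text{ for some }n\ge0\},\qquad
A=\bigcup_{g\in\Sigma,\ n\ge0}g\psi^n(U).
\]
The set $\Sigma$ is a semigroup containing $Id$. The set $A$ is open and, since $\psi(U)$ meets $U$, connected. It is mapped into itself by $\psi$ and by $\Sigma$.

Moreover, $A$ stays within bounded distance of $\Sigma o$. Indeed, a point of $A$ lies in a rectangle $R$ reached from $R_0$ by an arrow whose length is a multiple of $m$. If $R\xrightarrow{mn_0}h(R_0)$, then $h\in\Sigma$, and $h(R_0)$ is at bounded distance from $R$.

We have $\Sigma\ne\{Id\}$. Otherwise $\overline A$ would be a compact forward invariant subset of $\D$. It would project onto $S$, since $\phi$ is mixing, and so it would contain a point of $\pi^{-1}(P)$, whose forward orbit is unbounded.

For $g\in\Sigma\setminus\{Id\}$, let $g^+$ be its attracting point and $\eta_g$ a path in $A$ from $o$ to $g(o)$. If $\Sigma$ were contained in a cyclic group, the limit set of $X=\bigcup_{j\in\Z}g^j(A)$ would consist of the two fixed points of $g$. They are joined in $X$ by $\bigcup_jg^j(\eta_g)$, which contradicts the claim. Stabilizers of points of $\partial\D$ are cyclic, so there are $g_1,g_2\in\Sigma\setminus\{Id\}$ with $g_1^+\ne g_2^+$.

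For $h\in\Sigma$, the ray $\bigcup_{j\ge0}hg_i^j(\eta_{g_i})$ lies in $A$ and ends at $h(g_i^+)$. So any two of the points $h(g_i^+)$ are joined in $A$. These points are dense in the limit set of $A$. Indeed, any point $\xi$ of the limit set is a limit of points $h_n(o)$ with $h_n\in\Sigma$. Along a subsequence, $h_n$ converges to $\xi$ at all points of $\partial\D$ but one, hence at $g_1^+$ or at $g_2^+$. By the claim, the limit set of $A$ is $\partial\D$.

The same argument applies to $\psi^{-1}$. It shows that the connected set $B=\bigcup_{h\in\Sigma,\,n\ge0}h^{-1}\psi^{-n}(U)$ has limit set $\partial\D$. For any $g\in\Gamma$, the set $g(B)$ must then meet a path joining $g_1^+$ to $g_2^+$ in $A$. So $h_1^{-1}gh_2^{-1}\in\Sigma$ for some $h_1,h_2\in\Sigma$, and $g\in\Sigma$. We have proved that $\Sigma=\Gamma$.

Finally, take an arrow $R_0\xrightarrow{n}h(R_0)$ with $n\equiv1\pmod m$. Since $h^{-1}\in\Sigma$, it extends to an arrow from $R_0$ to itself of length congruent to $1$ modulo $m$. Together with $R_0\xrightarrow{m}R_0$, this gives $R_0\xrightarrow{n}R_0$ for all large $n$. Compose these loops with translates of fixed arrows for the generators of $\Gamma$ and their inverses.
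\end{proof}

\subsection{Crossings and topological horseshoes}\label{cross}

In this subsection and the next, $f$ is a $C^1$ diffeomorphism and $\wt p$ is a saddle as in the conclusion of theorem A. Choose a power $F$ of $\wt f$ fixing $\wt p$ with positive eigenvalues. By the Hartman--Grobman theorem, there are continuous coordinates near $\wt p$ in which $F(x,y)=(2x,y/2)$ on the closure of $Q=(-1,1)^2$. We may assume that $\pi$ is injective on $\overline Q$. Orient $W^u(\wt p)$ and $W^s(\wt p)$ by increasing $x$ and $y$, and count the intersection of the axes as positive.

For $g\in\Gamma$ and $\varepsilon=\pm1$, a \emph{$(g,\varepsilon)$-crossing} is a compact arc $\alpha\subset W^u(\wt p)\setminus\{\wt p\}$ such that $g^{-1}(\alpha)$ lies in $Q$, starts in $\{\varepsilon x<0\}$ and ends in $\{\varepsilon x>0\}$. We make three observations.

\medskip
(a) Let $\alpha\subset W^u(\wt p)$ and $\sigma\subset W^s(g(\wt p))$ be compact arcs, neither containing an endpoint of the other. After applying $g^{-1}F^n$ with $n$ large, $\sigma$ is a segment $\{0\}\times[y_0,y_1]\subset Q$. For small $\delta$, the arc $\alpha$ avoids the top and bottom of the box $[-\delta,\delta]\times[y_0,y_1]$, and its endpoints are outside the box. Then $\alpha\cdot\sigma$ is the number of subarcs traversing the box from left to right, minus the number traversing it from right to left. In particular, every $g\ne Id$ has a crossing of some sign.

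\medskip
(b) Let $\alpha$ be a $(g,\varepsilon)$-crossing. For small $r>0$ and then large $N$, the arc $F^{-N}(\alpha)$ is a segment $[a,b]\times\{0\}$ with $[a,b]\subset(-r,r)$. Put $R_\alpha=[a,b]\times[-1,1]$. As $N\to\infty$, the set $F^N(R_\alpha)$ converges to $\alpha$, and its sides $F^N(\{a,b\}\times[-1,1])$ converge to the endpoints of $\alpha$. Hence $g^{-1}F^N$ maps $R_\alpha$ into $Q$, its left side into $\{\varepsilon x<-r\}$ and its right side into $\{\varepsilon x>r\}$. For finitely many disjoint crossings, we can use the same $r$ and $N$, and the rectangles are disjoint.

\medskip
(c) A $(g',\varepsilon')$-crossing $\alpha'$ and a $(g,\varepsilon)$-crossing $\alpha$ give a $(g'g,\varepsilon'\varepsilon)$-crossing. To obtain it, take $r$ small and apply $F^N$ to a subarc of $\alpha'$ traversing $g'(R_\alpha)$ in the direction $\varepsilon'$.

\begin{lemma}\label{sign}
For every $g\in\Gamma$ there are infinitely many pairwise disjoint $(g,+1)$-crossings.
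\end{lemma}

\begin{proof}
If $\alpha$ is a $(g,+1)$-crossing, then each $F^j(\alpha)$, $j\ge0$, contains one, and these arcs go to infinity along $W^u(\wt p)$. So, by (a) and (c), it suffices to find an $(Id,-1)$-crossing.

Composing crossings for some $g\ne Id$ and for $g^{-1}$ gives a crossing $\alpha_1$ for $Id$. Suppose that it is positive. After shortening it, we may assume that $Z=\alpha_1\cap\{x=0\}$ lies in one stable branch. Let $\alpha\supset\alpha_1$ be an unstable arc from $\wt p$ to a point of $F^j(Z)$, with $j$ large. It contains $F^{-n}(\alpha_1)$ for all $n\ge0$. Close $\alpha$ by a stable arc $\sigma_0$ to get a loop $c$.

In the Euclidean coordinates of $\D$, the loop $c$ is a finite union of graphs. Each graph subtends an angle of at most $2\pi$ from any point off it. Hence the winding number of $c$ takes only finitely many values.

The sets $F^{-n}(Z)$ go to infinity along the stable branch. Near each of them the branch has points outside $\alpha$, because $\alpha$ leaves the branch there. Therefore we can find an arc $\sigma$ of the branch, disjoint from $\sigma_0$, which contains some $F^{-n}(Z)$ in its interior, and whose endpoints are off $c$ and have the same winding number. Then $\alpha\cdot\sigma=0$. In the count of (a), the arc $F^{-n}(\alpha_1)$ provides a traversal from left to right. So there is also one from right to left, and it gives an $(Id,-1)$-crossing.
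\end{proof}

\subsection{An equivariant choice of continua}\label{cont}

Fix finitely many disjoint $(g_a,+1)$-crossings, indexed by $a\in\mathcal A$. Let $R_a$ be the rectangles given by (b), with common $r$ and $N$. Define $G$ on $\bigcup R_a$ by $G=g_a^{-1}F^N$ on $R_a$. This map is injective, because $\pi$ is injective on $\overline Q$. Let $X$ be the compact set of points with a full $G$-orbit in $\bigcup R_a$, and $\iota:X\to\mathcal A^\Z$ the itinerary map. From now on $\sigma$ denotes the shift.

\begin{lemma}\label{select}
There is a Borel family of nonempty continua $K(w)\subset\iota^{-1}(w)$, $w\in\mathcal A^\Z$, such that $G(K(w))=K(\sigma w)$.
\end{lemma}

\begin{proof}
Call a continuum in $\overline Q$ \emph{vertical} if it meets the top and the bottom. We use two facts of plane topology. First, a compact subset of a rectangle meets every path from the left side to the right side if and only if it contains a vertical continuum. Second, of two disjoint vertical continua, exactly one separates the other from the left side, namely the one whose bottom points are further left. We say that it is \emph{to the left} of the other. By the first fact and (b), if $Z\subset\{|x|\le r\}$ is a vertical continuum, then $R_a\cap G^{-1}(Z)$ contains one for every $a$.

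Call a vertical continuum $Z_0$ \emph{admissible for $w$} if it begins a sequence of vertical continua $Z_j\subset R_{w_j}$, $j\ge0$, with $G(Z_j)\subset Z_{j+1}$. Let $Y(w)$ be the union of the admissible continua. Pulling back finitely many times and taking Hausdorff limits shows that $Y(w)\ne\emptyset$. Taking limits also shows that $\{(w,x):x\in Y(w)\}$ is closed. Every component of $Y(w)$ is vertical and $G(Y(w))\subset Y(\sigma w)$, so every component is admissible. Let $L(w)$ be the component containing the leftmost bottom point of $Y(w)$.

We claim that $G(L(w))\subset L(\sigma w)$. Otherwise $G(L(w))$ lies in a component $Z'$ of $Y(\sigma w)$ with $L(\sigma w)$ to its left. The compact set $Y_0=R_{w_0}\cap G^{-1}(L(\sigma w))$ is then disjoint from $L(w)$. It meets every path in $R_{w_0}$ from the left side to $L(w)$, because the image of such a path goes from $\{x<-r\}$ to $Z'$.

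The left side of $R_{w_0}$ is disjoint from $L(w)$. Let $Y_1$ be the part of $Y_0$ in the component of $R_{w_0}\setminus L(w)$ containing that side. It is compact and meets every path across $R_{w_0}$, so it contains a vertical continuum. This continuum is admissible for $w$ and lies to the left of $L(w)$, a contradiction.

By the claim, the continua $G^n(L(\sigma^{-n}w))$ decrease with $n$. Their intersection $K(w)$ is a nonempty continuum in $\iota^{-1}(w)$, and $G(K(w))=K(\sigma w)$. The leftmost bottom point of $Y(w)$ is a semicontinuous function of $w$. The condition that $x$ and $x'$ lie in one component of $Y(w)$ is closed in $(w,x,x')$. Hence $L$ and $K$ are Borel.
\end{proof}

\subsection{The $C^1$ case: three perturbation lemmas}\label{pert}

Here $S$ is any closed oriented surface. Let $\mathcal H$ be the set of orientation preserving $C^\infty$ diffeomorphisms whose chain recurrent set $\mathcal R(f)$ is hyperbolic and totally disconnected. For $f\in\mathcal H$, the set $\mathcal R(f)$ consists of finitely many sinks and sources and a set $\Lambda(f)$ of saddle type. Let $\theta(x)\in(0,\pi/2]$ be the angle between $E^u(x)$ and $E^s(x)$ at $x\in\Lambda(f)$. We need four classical facts.

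\begin{itemize}
\item[(H1)] $\mathcal H$ is $C^0$-dense among orientation preserving diffeomorphisms \cite{Sh,SS}.
\item[(H2)] The set $\mathcal R(f)$ is upper semicontinuous in the $C^0$ topology. If it is hyperbolic, then $C^1$-close maps have conjugate dynamics on their chain recurrent sets, with saddles corresponding to saddles ($\Omega$-stability \cite{Sh2}).
\item[(H3)] A compact invariant set is hyperbolic if and only if it carries a continuous field $\mathcal Q$ of nondegenerate quadratic forms with $f^*\mathcal Q-\mathcal Q$ positive definite. Then $\mathcal Q>0$ on $E^u$ and $\mathcal Q<0$ on $E^s$. This is the cone criterion in the form of \cite{Lw}.
\item[(H4)] For $f\in\mathcal H$ there is $K$ such that, for all small $r>0$, the set $\Lambda(f)$ has a finite partition into pieces of diameter at most $Kr$ and mutual distance at least $r$.
\end{itemize}

For (H4), recall that the stable and unstable foliations give $C^1$ coordinates in which a horseshoe is locally a product of two dynamically defined Cantor sets \cite[Chapter 4 and Appendix 1]{PT}. By bounded distortion, every short interval contains a gap of such a Cantor set whose length is a definite proportion of its own. Cutting along all gaps longer than a suitable multiple of $r$ gives the partition.

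A compact totally disconnected set lies in a finite union of disjoint open disks. We fix such a neighborhood of the initial chain recurrent set and identify it with an open subset of the oriented plane. All perturbations will take place there, so derivatives are matrices with positive determinant. We call $f'$ an \emph{$(\epsilon,\eta)$-perturbation} of $f$ if it is $\eta$-close to $f$ in the $C^0$ metric, equals $f$ outside the $\eta$-neighborhood of $\Lambda(f)$, and satisfies
\[
\|Df(y)^{-1}Df'(y)-I\|<\epsilon
\]
in that neighborhood. The number $\eta$ is always taken small.

The first lemma realizes a deformation of the derivative cocycle by a conjugacy. The conjugacy itself may be far from the identity in the $C^1$ topology.

\begin{lemma}\label{conj}
Let $f\in\mathcal H$ and $\Lambda=\Lambda(f)$. Let $C_t(x)\in GL_2(\R)$ be continuous on $[0,1]\times\Lambda$, with $C_0=I$. Put $A_t(x)=C_t(fx)Df(x)C_t(x)^{-1}$, and suppose that $\|Df(x)^{-1}A_t(x)-I\|<\epsilon$ for all $t$ and $x$. Then for every $\eta>0$ there is a smooth diffeomorphism $H$, with $\|DH-C_1\|<\eta$ on $\Lambda$, such that $HfH^{-1}$ is an $(\epsilon,\eta)$-perturbation of $f$.
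\end{lemma}

\begin{proof}
After a small uniform approximation, we may assume that $\Lambda$ has a finite clopen partition on whose pieces every $C_t$ is constant. Put $M=2\sup\|C_t(x)^{\pm1}\|$, fix a large integer $m$, and let $t_i=i/m$. Starting from $H_0=Id$, we construct diffeomorphisms $H_i$, as $C^0$-close to the identity as we wish, with $DH_i=C_{t_i}$ on $\Lambda$.

Suppose that $H_i$ is given. It changes sufficiently small distances in $\Lambda$ by a factor between $1/M$ and $M$. By (H4), for all sufficiently small $r$, the set $H_i(\Lambda)$ splits into pieces of diameter at most $M^2Kr$ and mutual distance at least $r$. The constant $M^2K$ does not depend on $i$ or $m$.

On each piece $Y$, the matrix $B=C_{t_{i+1}}C_{t_i}^{-1}$, evaluated at the corresponding points of $\Lambda$, is constant. Choose $y_0\in Y$ and a smooth function $\varphi$ with values in $[0,1]$, equal to $1$ near $Y$, supported in the $r/3$-neighborhood of $Y$, and with $|D\varphi|\le10/r$. On that neighborhood set
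\[
h(y)=y+\varphi(y)(B-I)(y-y_0),
\]
and let $h$ be the identity away from all the pieces. Then $\|Dh-I\|\le\kappa(m)$, where $\kappa(m)\to0$ as $m\to\infty$, uniformly in $i$ and $r$. So $h$ is a diffeomorphism. Put $H_{i+1}=hH_i$.

Write $f_i=H_ifH_i^{-1}$. The map $f_{i+1}$ differs from $f_i$ only on $\operatorname{supp}h\cup f_i^{-1}(\operatorname{supp}h)$. As $r\to0$, this set shrinks to the $f_i$-invariant set $H_i(\Lambda)$, on which $Df_i(H_ix)=A_{t_i}(x)$. So at each of its points $y$, for some $x\in\Lambda$ close to $y$,
\[
Df_{i+1}(y)=A_{t_i}(x)+O(\kappa(m))+o(1).
\]
Everywhere else $Df_{i+1}=Df_i$. The errors therefore do not accumulate with $i$. If $m$ is large and the successive values of $r$ are small enough, every $f_i$ is an $(\epsilon,\eta)$-perturbation of $f$. Take $H=H_m$.
\end{proof}

A periodic saddle is \emph{$\epsilon$-weak} if its return derivative has an eigenvalue $\lambda$ with $\big|\log|\lambda|\big|<\epsilon$. We call $f\in\mathcal H$ \emph{$\epsilon$-flexible} if there is a clopen set $V\subset\Lambda(f)$, on which $\theta<\epsilon$, such that the points of $\Lambda(f)$ whose orbits miss $V$ are finitely many and are $\epsilon$-weak. Every $f\in\mathcal H$ is $2$-flexible, with $V=\Lambda(f)$.

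The next two lemmas use Ma\~n\'e's rotation argument \cite{M} and Krieger's markers \cite{Kr}. Perturbing along towers is familiar from \cite{Bo}, and deforming a periodic orbit slowly across scales from \cite{BS}.

\begin{lemma}\label{angle}
Let $f$ be $\epsilon$-flexible, with $\epsilon\le2$. Let $\epsilon',\eta>0$ and $n\ge1$. There are an $(\epsilon,\eta)$-perturbation $f'$, smoothly conjugate to $f$, and a clopen set $Y\subset\Lambda(f')$ on which $\theta<\epsilon'$, with the following property. The set $E$ of points of $\Lambda(f')$ whose orbits miss $Y$ is finite and contains all saddles of period at most $n$. Each orbit in $E$ is $\epsilon$-weak or has a point where $\theta<\epsilon$.
\end{lemma}

\begin{proof}
\emph{Linear algebra.} Since $V$ is totally disconnected, there is a continuous function $\vartheta$ on $V$, with $|\vartheta|<\epsilon$, such that the rotation by $\vartheta(x)$ takes $E^u(x)$ to $E^s(x)$. Choose $\tau\in(0,1)$ with $2(1-\tau)<\epsilon'$. Let $\rho=\rho_t(x)$ be the rotation by $t\tau\vartheta(x)$, for $t\in[0,1]$.

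We always have $\rho E^u\ne E^s$. So, in a basis adapted to $E^u\oplus E^s$, there is a unique factorization
\[
\rho=L\Delta U,
\]
where $L$ is unipotent and fixes $E^s$, $U$ is unipotent and fixes $E^u$, and $\Delta$ is diagonal. The factors are continuous in $(t,x)$ and equal to $I$ at $t=0$, so the diagonal entries of $\Delta$ are positive.

For a linear map $M$ at $x$, write $M^{(j)}=Df^j(x)\,M\,Df^j(x)^{-1}$. By hyperbolicity, $L^{(j)}\to I$ as $j\to+\infty$ and $U^{(j)}\to I$ as $j\to-\infty$, uniformly in $(t,x)$. The map $\Delta^{(j)}$ is diagonal in the splitting at $f^j(x)$, with the same entries as $\Delta$. For a large integer $\ell$, put
\[
M_j=\begin{cases}U^{-1},&-\ell<j\le0,\\ L\Delta^{1-(j-1)/\ell},&1\le j\le\ell+1,\\ I,&\text{otherwise.}\end{cases}
\]
The products $M_{j+1}M_j^{-1}$ that can differ from $I$ are $U^{-1}$ for $j=-\ell$, $\rho$ for $j=0$, $L\Delta^{-1/\ell}L^{-1}$ for $1\le j\le\ell$, and $L^{-1}$ for $j=\ell+1$. We have $\|\rho-I\|<\epsilon$. For $j\ne0$, the maps $(M_{j+1}M_j^{-1})^{(j)}$ tend uniformly to $I$ as $\ell\to\infty$. So we can fix $\ell$ such that
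\begin{equation}\label{small}
\|(M_{j+1}M_j^{-1})^{(j)}-I\|<\epsilon\qquad\text{for all }j\in\Z,\ t\in[0,1],\ x\in V.
\end{equation}

\emph{Markers.} Put $N=\max(n,2\ell+2)$. Let $q$ range over the finitely many periodic points in $V$ with period $k_q\le N$. Choose disjoint clopen neighborhoods $N_q\subset V$ so small that $f^{\pm k_q}(N_q)$ lies in $V$ and avoids the other neighborhoods, and that $q$ is the only point whose whole $f^{k_q}$-orbit lies in $N_q$. Then an orbit meeting $V$ also meets $W=V\setminus\bigcup N_q$, unless it is the orbit of some $q$.

Cover $W$ by clopen subsets $W_1,\dots,W_k$, each disjoint from its first $N$ iterates. Put
\[
Y_1=W_1,\qquad Y_{i+1}=Y_i\cup\Big(W_{i+1}\setminus\bigcup_{|j|\le N}f^j(Y_i)\Big).
\]
The clopen set $Y_k$ is disjoint from its first $N$ iterates and meets every orbit that meets $W$. The orbits missing $Y_k$ are exactly those missing $V$ and those of the points $q$. They include all saddles of period at most $n$.

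\emph{The conjugacy.} Define $C_t(f^jx)=M_j^{(j)}$ for $x\in Y_k$ and $-\ell\le j\le\ell+2$, and $C_t=I$ elsewhere. At such a point $f^j(x)$, we have $Df^{-1}A_t=(M_{j+1}M_j^{-1})^{(j)}$. At all other points $A_t=Df$. By \eqref{small}, lemma \ref{conj} applies and gives $f'=HfH^{-1}$. Put $Y=H(Y_k)$.

For $x\in Y_k$ and $t=1$, the map $C_1(x)=U^{-1}$ sends $E^u$ to $E^u$ and $E^s$ to $\rho^{-1}E^s$. These lines make an angle of at most $(1-\tau)|\vartheta|<\epsilon'$. On the orbits missing $Y_k$, we have $C_1=I$. Since $DH$ is arbitrarily close to $C_1$ and smooth conjugacy preserves eigenvalues, the lemma follows.
\end{proof}

\begin{lemma}\label{weak}
Let $f'$ be as in lemma \ref{angle}. For every $\eta>0$ there is a $(4\epsilon,\eta)$-perturbation $f''\in\mathcal H$ of $f'$ which is $\epsilon'$-flexible, and whose saddles of period at most $n$ are all $\epsilon'$-weak.
\end{lemma}

\begin{proof}
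To simplify notation, write $f$ for $f'$.

\emph{A path of cocycles over $E$.} Consider an orbit in $E$, with return derivative $A$ at a point $q$. If it has an eigenvalue $\lambda$ with $|\log|\lambda||<\epsilon$, put $B_t=|\lambda|^{-t}I$. Otherwise choose $q$ with $\theta(q)<\epsilon$, and let $B_t$ be the rotation by $t\vartheta$, where $|\vartheta|=\theta(q)$ and $B_1E^u=E^s$. In both cases $\|B_t-I\|<4\epsilon$ for $t\in[0,1]$, because $\epsilon\le2$.

In both cases $AB_1$ is not a saddle. This is clear in the first. In the second, if $\lambda_u,\lambda_s$ are the eigenvalues of $A$, then
\[
|\operatorname{tr}(AB_1)|=|2\lambda_s\cos\vartheta|<1+\lambda_u\lambda_s=1+\det(AB_1).
\]
At the first time when $AB_t$ ceases to be a saddle, it has an eigenvalue of modulus one. Stop the path shortly before that time and reparametrize it by $[0,1]$. Put $B_t(q)=B_t$, and $B_t=I$ at the other points of the orbit. We obtain a smooth path $A_t=Df\,B_t$ of cocycles of saddle type over $E$, with $A_0=Df$ and all orbits $\epsilon'$-weak for $A_1$.

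\emph{The perturbation.} Fix a smooth function $\beta:\R\to[0,1]$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For small $\delta>0$, $s\in[0,1]$ and $y$ near $q\in E$, put
\[
\chi(y)=\beta(\delta\log|y-q|),\qquad \psi_s(y)=q+B_{s\chi(y)}(q)(y-q).
\]
Extend $\psi_s$ by the identity, and let $f_s=f\psi_s$. The support of $\psi_s$ lies within $e^{-1/\delta}$ of $E$, and $D\psi_s(y)=B_{s\chi(y)}(q)+O(\delta)$. So $\psi_s$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. For small $\delta$, the map $f''=f_1$ is a $(4\epsilon,\eta)$-perturbation of $f$, with derivative $A_1$ on $E$. The ratio $|f_s(y)-f(q)|/|y-q|$ is bounded above and below, so near $E$
\begin{equation}\label{slow}
\chi(f_sy)-\chi(y)=O(\delta).
\end{equation}

\emph{Hyperbolicity.} Take $\mathcal Q$ as in (H3) for $\mathcal R(f)$, and extend it to a compact neighborhood on which the inequality persists. For each $t$, the fields $\mathcal Q^t$ of forms over $E$ with $A_t^*\mathcal Q^t-\mathcal Q^t>0$ make up a nonempty convex set, and the condition is open in $t$. These forms are nondegenerate, being positive on the unstable line and negative on the stable one. A partition of unity gives a continuous path $\mathcal Q^t$ of such fields with $\mathcal Q^0=\mathcal Q|_E$. Near $q\in E$, replace $\mathcal Q_y$ by
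\[
\mathcal Q'_y=\mathcal Q_y-\mathcal Q^0_q+\mathcal Q^{s\chi(y)}_q .
\]
The maps and forms are affected only at points $y$ within $O(e^{-1/\delta})$ of some $q\in E$. At these points, $Df_s(y)$, $\mathcal Q'_y$ and $\mathcal Q'_{f_sy}$ are within $o(1)$ of $A_t(q)$, $\mathcal Q_q^t$ and $\mathcal Q^t_{fq}$, where $t=s\chi(y)$. Here we used \eqref{slow}. So for small $\delta$, the field $\mathcal Q'$ is nondegenerate and $f_s^*\mathcal Q'-\mathcal Q'>0$.

By (H2) and (H3), $\mathcal R(f_s)$ is hyperbolic for every $s\in[0,1]$. By $\Omega$-stability and the connectedness of $[0,1]$, the dynamics on $\mathcal R(f'')$ and $\mathcal R(f)$ are conjugate. Hence $f''\in\mathcal H$, and it has the same number of saddles of period at most $n$ as $f$. All of these therefore lie in $E$ and are $\epsilon'$-weak.

\emph{Flexibility.} Near $q\in E$, put $\mathcal V(y)=\mathcal Q_q^{\chi(y)}(y-q)$. Uniformly in $\delta$, we have $f''(y)-f(q)=A_{\chi(y)}(q)(y-q)+O(|y-q|^2)$. With \eqref{slow}, this gives $c>0$ and an open neighborhood $N_0$ of $E$, both independent of small $\delta$, on which
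\[
\mathcal V(f''y)-\mathcal V(y)\ge c\,|y-q|^2 .
\]
Along a full orbit in $N_0$, the function $\mathcal V$ is bounded and nondecreasing. So the orbit tends to $E$, and $\mathcal V$ tends to $0$, in both time directions. Thus $\mathcal V$ is constant along it, and the orbit lies in $E$.

Next, choose $m$ so large that, at every point of $Y$, each line of the cone $Df^m\{\mathcal Q\ge0\}$ makes an angle less than $\epsilon'$ with each line of $Df^{-m}\{\mathcal Q\le0\}$. This is possible because the cones shrink uniformly to $E^u$ and $E^s$. Choose an open neighborhood $\widehat Y$ of $Y$ such that this remains true on its closure, and its closure meets $\Lambda(f)$ only in $Y$. The iterates of that closure avoid $E$. So for small $\delta$, neither $f$ nor $\mathcal Q$ is changed on its iterates of order at most $m$. By (H3), the angle for $f''$ is less than $\epsilon'$ on $V''=\widehat Y\cap\Lambda(f'')$. By (H2), $\Lambda(f'')$ avoids $\partial\widehat Y$ for small $\delta$, so $V''$ is clopen.

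Finally, for small $\delta$, every orbit in $\Lambda(f'')$ missing $\widehat Y$ stays in $N_0$, and hence lies in $E$. Otherwise, letting $\delta\to0$, we would get an $f$-orbit in $\Lambda(f)$ that misses $Y$ and has a point outside $N_0$. This contradicts the definition of $E$. So $f''$ is $\epsilon'$-flexible.
\end{proof}

\section{Proof of theorem 1}

The implications $5\Rightarrow4\Rightarrow3\Rightarrow2$ are immediate.

\medskip\noindent$1\Rightarrow2$. By Lellouch's theorem, rotation vectors of periodic orbits are dense in a ball around $0$. Choose such vectors $v_1,\dots,v_k$ that are the vertices of a simplex with $0$ in its interior, and that satisfy $v_i\wedge v_j\ne0$ for $i\ne j$. Let $\gamma_i$ be the geodesics followed by these orbits. Each $[\gamma_i]$ is a positive multiple of $v_i$. So the classes $[\gamma_i]$ span $H_1(S,\R)$ and satisfy a positive linear relation, and the $\gamma_i$ intersect pairwise.

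If they did not fill, their connected union would lie in one component of the complement of an essential simple closed curve. The loops in such a component do not span $H_1(S,\R)$. Hence the system is balanced.

\medskip\noindent$2\Rightarrow5$. The identity is realized at all times, since $\wt f$ has a fixed point. Let $g\ne Id$. After conjugating $g$, we may assume that $1+|g|\le C_2\|g\|$, where $C_2$ is a constant independent of $g$. Take $\phi$ from lemma \ref{pA}, and let $n\ge C_1C_2\|g\|$. By proposition \ref{graph}, there is $\wt x$ with $\wt\phi^{nj}(\wt x)\in g^j(R_0)$ for all $j$. By Handel's theorem, any point of $\wt s^{-1}(\wt x)$ has a bounded orbit under $g^{-1}\wt f^n$. Brouwer's theorem gives a fixed point of this map.

\medskip\noindent$2\Rightarrow1$. Choose $g_1,\dots,g_k\in\Gamma$ whose homology classes have $0$ in the interior of their convex hull. By proposition \ref{graph}, for some $n$ there are arrows $R_0\xrightarrow{n}g_i(R_0)$ for all $i$. Fix a path of length $n$ in the Markov graph for each of them, and concatenate these paths independently with probabilities $t_i>0$. Averaging over $n$ iterates gives an ergodic $\phi$-invariant measure with rotation vector $\frac1n\sum t_i[g_i]$. These vectors fill a neighborhood of $0$. Each of the measures is the image under $s$ of an ergodic $f$-invariant measure. The rotation vectors agree, since $\wt s$ moves points a bounded distance. \qed

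\section{Proof of theorem 2}

Suppose first that the saddle exists, and let $g\ne Id$. Take a rectangle $R_\alpha$ as in (b) of subsection \ref{cross}. Each path across $R_\alpha$ has a subpath whose image under $g^{-1}F^N$ again crosses $R_\alpha$. So $g^{-1}F^N$ has a bounded forward orbit, and hence a fixed point. By theorem \ref{t1}, $0\in\inte\rho_{erg}(f)$. This argument uses only topological crossings.

Conversely, suppose that $0\in\inte\rho_{erg}(f)$. By theorem \ref{t1}, theorem A applies, so subsections \ref{cross} and \ref{cont} are available. The saddle we construct may differ from the one given by theorem A.

\medskip\noindent\emph{Step 1: a cocycle over an odometer.} Choose $b_0,\dots,b_{m-1}\in\Gamma$ such that $b_0=b_1=b_{m-1}=Id$ and $\{b_2,\dots,b_{m-2}\}$ is a symmetric generating set. Let $\mathcal A=\{0,\dots,m-2\}\times\{0,1\}$. By lemma \ref{sign}, we can choose disjoint positive crossings indexed by $\mathcal A$, with $g_{(i,e)}=b_i^{-1}b_{i+1}$. Let $N$, $G$, $X$ and $K$ be as in subsection \ref{cont}. The projection $\pi$ conjugates $G|_X$ to the restriction to $\pi(X)$ of the power $\Phi$ of $f$ lifted by $F^N$.

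Let $\Omega$ be the product of the $m$-adic integers $z=\sum z_jm^j$ with $\{0,1\}^\Z$. Give it the product $\nu$ of Haar measure and the fair Bernoulli measure. The map $T(z,e)=(z+1,\sigma e)$ is ergodic. For almost every $\omega=(z,e)$, let $j$ be the first index with $z_j\ne m-1$. Assign to $\omega$ the symbol $(z_j,e_0)$, and put $c(z)=b_{z_j}^{-1}b_{z_j+1}$. Let $w(\omega)\in\mathcal A^\Z$ be the sequence of symbols along the $T$-orbit of $\omega$, and let $\nu'=w_*\nu$.

The cocycle $c$ is of the product type familiar in orbit equivalence theory. Put $a_k(z)=b_{z_k}\cdots b_{z_1}b_{z_0}$. Since $b_0=b_{m-1}=Id$, we have $c(z)=a_k(z)^{-1}a_k(z+1)$ whenever the carry does not go beyond digit $k$. So, if $k\ge1$, $z_k=0$ and $1\le i\le m-1$, the product telescopes:
\begin{equation}\label{tel}
c(z)\,c(z+1)\cdots c(z+im^k-1)=a_{k-1}(z)^{-1}\,b_i\,a_{k-1}(z).
\end{equation}

\medskip\noindent\emph{Step 2: the continua are almost surely points.} Push $\nu'$ forward by a measurable selection of a point of $K(w)$, and take averages under $G$. All the resulting measures project to $\nu'$ and are carried by the invariant set $X_0=\{x\in X:x\in K(\iota x)\}$. By Lusin's theorem, $K$ is continuous on compact sets of $\nu'$-measure arbitrarily close to one. Over such a set, $X_0$ is closed. So any weak limit of the averages is also carried by $X_0$. Taking an ergodic component, we get an ergodic $G$-invariant measure $\mu$ with $\mu(X_0)=1$ and $\iota_*\mu=\nu'$. It has a Bernoulli factor, so $\pi_*\mu$ has positive entropy for $\Phi$.

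We now argue as in \cite[section 3]{CGLT}. If a point of $\pi(X)$ lies on the stable or unstable manifold of a periodic point, then its itinerary is eventually periodic in the future or in the past. Almost no $w$ has either property. So, for $\mu$-almost every $x$, the connected set $\pi(K(\iota x))$ avoids the boundaries of the small disks around $\pi(x)$ given by (P1). It follows that $K(\iota x)=\{x\}$.

Thus $K(w(\omega))$ is a single point $\xi(\omega)$ for almost every $\omega$. We have $\xi_*\nu=\mu$ and
\begin{equation}\label{hol}
F^{Nn}(\xi(\omega))=c(z)\,c(z+1)\cdots c(z+n-1)\big(\xi(T^n\omega)\big).
\end{equation}

\medskip\noindent\emph{Step 3: returns to a Pesin set.} Apply (P2) to $\pi_*\mu$ with a small $\eta$. Let $A=(\pi\xi)^{-1}(\Lambda)$, a set of positive $\nu$-measure. Let $u(z)$ be the Bernoulli measure of the slice of $A$ over $z$. Then
\[
\lim_{k\to\infty}\nu\Big(\{z_k=0\}\cap\bigcap_{i=0}^{m-1}T^{-im^k}A\Big)=\frac1m\int u^m\,dz>0 .
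\]
Indeed, if $A$ depends on finitely many coordinates, equality holds for large $k$. This is because adding $im^k$ does not change the digits below $k$, while the relevant Bernoulli coordinates become independent. The general case follows by approximation in measure.

So there are $k\ge1$ and $\omega=(z,e)$ with $z_k=0$ and $T^{im^k}\omega\in A$ for $0\le i\le m-1$. Put
\[
\Psi=F^{Nm^k},\qquad h_i=a_{k-1}(z)^{-1}b_i\,a_{k-1}(z).
\]
Apply (P2) to each of these returns, and lift the shadowing orbits. If $\eta$ is small enough, \eqref{tel} and \eqref{hol} give points $\wt y_1,\dots,\wt y_{m-1}$ near $\xi(\omega)$ such that $\wt y_i$ is a hyperbolic fixed saddle of $h_i^{-1}\Psi^i$. The local unstable manifold of each one meets the local stable manifold of every other transversely. Since $h_1=Id$, the point $\wt q=\wt y_1$ is fixed by $\Psi$.

\medskip\noindent\emph{Step 4: conclusion.} Let $\Sigma$ be the set of $g\in\Gamma$ such that $W^u(\wt q)$ meets $W^s(g(\wt q))$ transversely at a point other than $\wt q$. By the $\lambda$-lemma, $\Sigma$ is a semigroup. Apply the $\lambda$-lemma also to $h_i^{-1}\Psi^i$ at $\wt y_i$, for $h_i\ne Id$. For all large $n$, the curve
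\[
(h_i^{-1}\Psi^i)^n\big(W^u(\wt q)\big)=W^u(h_i^{-n}(\wt q))
\]
meets $W^s(\wt q)$ transversely. So $h_i^n\in\Sigma$ for all large $n$.

The elements $h_2,\dots,h_{m-2}$ form a conjugate of a symmetric generating set, so they too form a symmetric generating set. Each $h_i=h_i^{n+1}(h_i^{-1})^n$ belongs to $\Sigma$. Therefore $\Sigma=\Gamma$, and $\wt q$ is the required saddle. \qed

\begin{proof}[Proof of corollary \ref{c1}]
The finitely many transverse intersections for a symmetric generating set persist under $C^1$-small perturbations. By the $\lambda$-lemma they imply all the others, which gives openness. For density, approximate $f$ in the $C^1$ topology by smooth diffeomorphisms that agree with it on the finitely many periodic orbits of a balanced system. Then apply theorems \ref{t1} and \ref{t2}.
\end{proof}

\section{Proof of theorem 3}

By (H1), it suffices to approximate a given $f_0\in\mathcal H$. Put $\epsilon_k=2^{1-k}$, so that $f_0$ is $\epsilon_0$-flexible. Suppose that $f_k\in\mathcal H$ is $\epsilon_k$-flexible. Apply lemmas \ref{angle} and \ref{weak} with $\epsilon=\epsilon_k$, $\epsilon'=\epsilon_{k+1}$, $n=k+1$ and a small $\eta_k$. We get an $\epsilon_{k+1}$-flexible map $f_{k+1}\in\mathcal H$, all of whose saddles of period at most $k+1$ are $\epsilon_{k+1}$-weak.

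Choose the $\eta_k$ so small that all perturbations, and their images, stay in a fixed compact part of the chart of subsection \ref{pert}, and that $\sum\eta_k$ is as small as desired. Then $f_k$ converges uniformly to a map $f$ close to $f_0$. Moreover,
\[
Df_{k+1}=Df_k\,(I+O(\epsilon_k))
\]
uniformly. Since $\sum\epsilon_k<\infty$, the derivatives $Df_k$ and their inverses converge uniformly. So $f_k\to f$ in the $C^1$ topology, and $f$ is a $C^1$ local diffeomorphism. Being homotopic to $f_0$, it is a covering of degree one, hence a diffeomorphism.

Suppose that $f$ has a hyperbolic saddle of period $n$. For large $k$, its continuation is a saddle of $f_k$ of period $n$, with eigenvalues converging to those for $f$. But for $k\ge n$, every such saddle of $f_k$ is $\epsilon_k$-weak. So the saddle of $f$ has an eigenvalue of modulus one, a contradiction. \qed

\begin{proof}[Proof of corollary \ref{c2}]
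Take a finite filling family of closed geodesics, with both orientations. By isotopy extension, there is a smooth isotopy from the identity that carries distinct points once around loops freely homotopic to these curves. Modify its endpoint near these fixed points so that they become sinks. Each sink has a small closed disk around it that is mapped into its own interior.

Every sufficiently $C^0$-close diffeomorphism is isotopic to the identity and has a fixed point in each of these disks, following the same geodesic. So it has a fully essential system of curves. By theorem \ref{t3}, some such $C^1$ diffeomorphism has no hyperbolic periodic saddle, and hence no hyperbolic horseshoe. By lemma \ref{pA} and Handel's theorem, a subsystem of it has a relative pseudo-Anosov map as a factor. Its topological entropy is therefore positive.
\end{proof}

\end{document}
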